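\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Cert}{\mathsf{Cert}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\GapCol}{\mathsf{GapCol}}
\newcommand{\nx}{\mathsf{nx}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\E}{\mathbb{E}}

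\title{Macaulay Bases, Rank, and the NP-Hardness of\\ Hypergraph Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known efficient algorithms use $N^{\Omega(1)}$ colors to color a
$2$-colorable $k$-uniform hypergraph on $N$ vertices. The known lower bounds are
far smaller: $(\log N)^{\Omega(1)}$ colors if $\mathsf{P}\ne\mathsf{NP}$, and
$2^{(\log N)^{1/10-o(1)}}$ colors if $\mathsf{NP}$ has no quasi-polynomial time
algorithms. We show that for every $\beta>0$ there is a constant $k$ for which it
is $\mathsf{NP}$-hard to color a $2$-colorable $k$-uniform hypergraph with
$2^{(\log N)^{1-\beta}}$ colors, and even to find an independent set of density
$2^{-(\log N)^{1-\beta}}$. If $\mathsf{NP}$ has no subexponential time
algorithms, the bound improves to $N^{1/(\log\log N)^{\beta}}$ colors.

The reduction uses a low-error verifier all of whose checks are linear, except
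for one disjunction of two linear equations. We build it from the zero-on-variety
test of Amireddy, Behera, Srinivasan, Sudan, and Willumsgaard. Their Macaulay
basis certificate is linear in the polynomial being certified, and it is read at
a constant number of points whatever the variety. Applying it to a constant
number of cubes, and then to a product of Hamming balls, lets us check any linear
functional with constantly many field elements and almost polynomially small
error.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves an almost polynomial $\mathsf{NP}$-hardness bound for
approximate hypergraph coloring. A set of vertices is \emph{independent} if it
contains no edge, and a coloring is a partition into independent sets. Given a
$2$-colorable $k$-uniform hypergraph on $N$ vertices, with $k\ge3$ constant, the
known polynomial time algorithms use $N^{\Omega(1)}$ colors~\cite{AKMR,CF}.
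Guruswami, H{\aa}stad, and Sudan~\cite{GHS} ruled out any constant number of
colors. To our knowledge the best bound under $\mathsf{P}\ne\mathsf{NP}$, for any
constant $k$, is $(\log N)^{\Omega(1)}$, due to Bhangale~\cite{Bha}.

More is known under quasi-polynomial time reductions. Guruswami, Harsha,
H{\aa}stad, Srinivasan, and Varma~\cite{GHHSV} gave the first
super-polylogarithmic bound. Khot and Saket~\cite{KS17} reached
$2^{(\log N)^{\Omega(1)}}$, and Huang~\cite{Huang} improved the exponent to
$1/10-o(1)$. For hypergraphs that only become $2$-colorable after a small
fraction of the vertices is deleted, Khot and Saket~\cite{KS14} had already
obtained $2^{(\log N)^{1-\beta}}$ for every $\beta>0$. This leaves two questions.
Does the last bound hold for hypergraphs that are truly $2$-colorable? Does any
super-polylogarithmic bound follow from $\mathsf{P}\neq\mathsf{NP}$ alone? We
answer both positively with one reduction.

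The idea that drives the reduction comes from Amireddy, Behera, Srinivasan, Sudan,
and Willumsgaard~\cite{ABSSW25}, who used it to prove the PCP theorem with one
composition step. They certify that a polynomial vanishes on a variety by
expanding it in a \emph{Macaulay basis} and bundling the coefficients into a
single polynomial. They then change the parameters of their PCP by changing the
variety. Their setting is constant soundness error. We use their certificate at
very small error, and we rely on the fact that it is linear.

Our result has two limitations. The uniformity $k$ is a large constant, of size
$2^{O(1/\beta)}$, so we do not improve the known bounds for small $k$. We also do
not reach $N^{\Omega(1)}$ colors, even under the stronger assumption.

\subsection{Overview of Our Construction}

\paragraph{Certifiers.}
Let $W$ be a vector space over $\F=\F_q$, with $q=2^m$. A prover supplies a table
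$\pi:W\to\F$ and claims that it is linear. A \emph{certifier} takes any
$\varphi\in W$, picks a constant number of further vectors at random, and checks
that $\pi$ respects the linear relations among them. We ask that every table come
with a short list of linear maps, such that the check passes with probability at
most $q^{-\Omega(1)}$ whenever no map on the list explains $\pi(\varphi)$.
Sampling from all of $W$ would need about $q^{\dim W}$ coin sequences. We use only
$q^{O(T)}$, where $T$ is an arbitrarily small power of $\log\dim W$.

\paragraph{Certifiers from zero-on-variety tests.}
Index a basis of $W$ by the points of a variety $V$, and interpolate it by a
polynomial $P$ with coefficients in $W$. Then $\varphi$ is a weighted sum of the
values of $P$ on $V$. Its prefix sums satisfy a recurrence, which says that a
certain polynomial vanishes on $V$. The certificate of~\cite{ABSSW25} turns this
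into a linear relation among $\varphi$ and just \emph{three} polynomial
evaluations. To check an evaluation we restrict to a curve. The restriction lives
in a much smaller space, on which we recurse. A constant number of cubes $H^T$
bring the dimension down to $O(T^2)$. A product of five Hamming balls, the variety
introduced in~\cite{ABSSW25}, then brings it down to $101$ with $O(T)$ more random
field elements. (See Section~\ref{sec:cert}.)

\paragraph{One disjunction suffices.}
Linear checks alone cannot give hardness with perfect completeness. We encode a
formula as a linear space of matrices. If the formula is satisfiable, the space
contains $zz^{\top}$ for a Boolean vector $z$ with $z_0=1$. Otherwise every matrix
$M$ in it with $M_{00}\ne0$ has rank above $m$. For a Boolean vector $y$, one of
$y$ and $y+e_0$ lies in the kernel of $zz^\top$, while for a matrix of large rank
this is rare. This is the only nonlinear check we make. (See
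Section~\ref{sec:rank}.)

\paragraph{From tables to independent sets.}
The vertices of our hypergraph are linear combinations of the vectors read by the
certifier. An edge consists of two parts, one for each side of the disjunction.
The part for the true side has an odd number of vertices of each color, counted
with multiplicity. A Fourier argument turns an independent set of density $\delta$
into a table that passes with probability $\Omega(\delta^{O(1)})$. (See
Section~\ref{sec:main}.)

\paragraph{Related constructions.}
A recursion of constant depth with error $2^{-(\log n)^{1-\beta}}$ is due to
Dinur, Fischer, Kindler, Raz, and Safra~\cite{DFKRS}, and ours has the same shape.
Their theorem concerns general constraints over a large alphabet, whereas we need
the constraints to be linear. The certificate of~\cite{ABSSW25} extends one of
Ben-Sasson and Sudan~\cite{BS}, and was used in~\cite{ABSSW26} for a PCP without
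composition.

The use of rank in hypergraph coloring, and the disjunction test for quadratic
forms, are due to Khot and Saket~\cite{KS17}. The test descends from
H{\aa}stad's~\cite{Has}, and our Fourier argument is in the style
of~\cite{GHS,Hol}. Guruswami, Ren, and Tang~\cite{GRT} obtain a rank gap of $1$
versus $r$ in time $n^{O(\log r)}$, which is slightly too slow for us. We get
polynomial time by adapting the method of power sums, Hankel matrices and
valuations from OpenAI's hardness proof for the closest vector
problem~\cite{OAIa}. That method was developed further in~\cite{Song,Gao,HS}. The
adaptation is only a tool here, and we claim no novelty for it.

Recent progress on coloring has concerned small uniformity. It includes
$\mathsf{NP}$-hardness of coloring $3$-colorable graphs with any constant number
of colors~\cite{OAIb}, and polylogarithmic hardness for $2$-colorable $3$-uniform
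hypergraphs~\cite{BKR}. These results are incomparable with ours.

\section{Formal Statement of Our Results}

Logarithms are in base $2$, and all reductions are deterministic.

\begin{definition}[Gap coloring]
$\GapCol_k(\delta)$ is the problem of deciding, for a $k$-uniform hypergraph on
$N$ vertices, whether it is $2$-colorable or all its independent sets have fewer
than $\delta(N)\cdot N$ vertices.
\end{definition}

Any algorithm that colors $2$-colorable hypergraphs with $1/\delta$ colors, or
finds independent sets of density $\delta$ in them, solves $\GapCol_k(\delta)$.
All our results are instances of the following theorem, proved in
Section~\ref{sec:main}.

\begin{framed}
\begin{theorem}[Main Theorem]\label{thm:main}
For every integer $J\ge1$ there are an integer $k=2^{O(J)}$, constants $C,c>0$,
and an algorithm with the following behavior. It takes a $3$-CNF formula $\Phi$ of
size $n$ and integers $T,m$ satisfying
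\[
T\ge C,\qquad T^J\ge C\log n,\qquad
C\Big(\frac{\log n}{T}+\log T\Big)\le m\le n .
\]
In time $2^{CmT}$ it outputs a $k$-uniform hypergraph on $N\le 2^{CmT}$ vertices
such that:
\begin{itemize}
\item \textbf{Completeness}: If $\Phi$ is satisfiable, the hypergraph is
$2$-colorable.
\item \textbf{Soundness}: Otherwise, every independent set has at most $2^{-cm}N$
vertices.
\end{itemize}
\end{theorem}
\end{framed}

In the next three proofs $n$ is sufficiently large.

\begin{theorem}[Almost polynomial $\mathsf{NP}$-hardness]\label{thm:np}
For every $\beta\in(0,1)$ there is $k=2^{O(1/\beta)}$ such that
$\GapCol_k\big(2^{-(\log N)^{1-\beta}}\big)$ is $\mathsf{NP}$-hard.
\end{theorem}
\begin{proof}
Take $J=\lceil4/\beta\rceil$, $T=\lceil(\log n)^{\beta/2}\rceil$ and
$m=\lceil 2C(\log n)/T\rceil$ in Theorem~\ref{thm:main}. Then $mT=O(\log n)$, so
the reduction takes polynomial time. Also
$cm=\Omega((\log n)^{1-\beta/2})$, which exceeds $(\log N)^{1-\beta}$.
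\end{proof}

\begin{corollary}
There are absolute constants $k$ and $c'>0$ such that
$\GapCol_k\big(2^{-c'\sqrt{\log N}}\big)$ is $\mathsf{NP}$-hard.
\end{corollary}
\begin{proof}
Take $J=2$, $T=\lceil\sqrt{C\log n}\,\rceil$ and $m=\lceil2C(\log n)/T\rceil$.
\end{proof}

\begin{corollary}
For every $\beta\in(0,1)$ there is $k$ such that
$\GapCol_k\big(N^{-1/(\log\log N)^\beta}\big)$ has no polynomial time algorithm,
unless $\mathsf{NP}\subseteq\bigcap_{\eps>0}\mathsf{DTIME}(2^{n^\eps})$.
\end{corollary}
\begin{proof}
Take $J$ and $T$ as in Theorem~\ref{thm:np}. For any $\eps\in(0,1)$ take
$m=\lceil n^{\eps/2}\rceil$. The reduction runs in time $2^{o(n^\eps)}$. Since
$\log N\le CmT$, we have $\log N/(\log\log N)^\beta=O(mT/(\log m)^\beta)=o(m)$.
\end{proof}

\section{Preliminaries}

Throughout, $q=2^m$, $\F=\F_q$, and $\Tr:\F\to\F_2$ is the trace. Random choices
are uniform unless we say otherwise. By the Schwartz--Zippel lemma, a nonzero
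polynomial of degree at most $D$ vanishes on at most a $D/q$ fraction of $\F^s$.
The next two facts are standard.

\begin{fact}[Small-bias vectors, after \cite{AGHP}]\label{fact:bias}
For every $\nu\ge1$ there are multisets $\mathcal X\subseteq\F^\nu$ and
$\mathcal Y\subseteq\F_2^\nu$, of size at most $(\nu q^2)^2$ and computable in
time $\poly(\nu,q)$, such that:
\begin{enumerate}
\item $\Pr_{x\in\mathcal X}[\langle v,x\rangle=0]\le2/q$ for every nonzero
$v\in\F^\nu$.
\item $\Pr_{y\in\mathcal Y}[y\in S]\le2/q$ for every affine subspace
$S\subseteq\F_2^\nu$ of codimension at least $m$.
\end{enumerate}
\end{fact}
\begin{proof}
Let $E$ extend $\F$, with $\nu q\le|E|\le\nu q^2$. For $\alpha,\xi\in E$ put
$x_i=\Tr_{E/\F}(\alpha\xi^i)$ and $y_i=\Tr_{E/\F_2}(\alpha\xi^i)$, for
$0\le i<\nu$. If $v\ne0$, then $\sum_iv_i\xi^i=0$ with probability at most $1/q$.
For all other $\xi$, the value $\langle v,x\rangle$ is uniform. This gives the
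first item. The same argument shows that every nonzero $\F_2$-linear form in $y$
has bias at most $1/q$. Expanding the indicator of $S$ in characters gives the
second item.
\end{proof}

\begin{fact}\label{fact:jensen}
Let $g\ge0$ and $w_1,\dots,w_K$ be random variables on a finite probability space,
and let $g_i=\E[g\mid w_i]$. Then $\E[g\,g_1\cdots g_K]\ge(\E g)^{K+1}$.
\end{fact}
\begin{proof}
Assume $\delta=\E g>0$, and let $\mu$ have density $g/\delta$. By convexity of
$x\log x$, we have $\E_\mu[\log g_i]=\E[g_i\log g_i]/\delta\ge\log\delta$.
Jensen's inequality then gives $\E_\mu[g_1\cdots g_K]\ge\delta^K$.
\end{proof}

\subsection{Low-degree Testing}

A \emph{degree $D$ lines table} assigns to each line $\lambda\subseteq\F^s$ a
polynomial $G_\lambda$ on $\lambda$ of degree at most $D$. Below, $(\lambda,u)$ is
a random line and a random point on it. We use the theorem of Harsha, Kumar,
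Saptharishi, and Sudan, with their error term $\eps_0$ set to $\eta/2$.

\begin{theorem}[Line-point test {\cite[Section 1.2]{HKSS}}]\label{thm:ldt}
There is an absolute constant $A_0$ such that the following holds whenever
$D\ge1$, $0<\eta\le1/2$ and $q\ge(D/\eta)^{A_0}$. If $f:\F^s\to\F$ and a degree
$D$ lines table satisfy $\Pr[G_\lambda(u)=f(u)]\ge\eta$, then some polynomial of
degree at most $D$ agrees with $f$ on at least an $\eta/2$ fraction of $\F^s$.
\end{theorem}

We assume $A_0\ge8$. The list form follows by a standard argument
(cf.~\cite{AS}).

\begin{corollary}\label{cor:list}
For such $D,\eta,q$, every $f:\F^s\to\F$ has a list $\cP$ of at most $8/\eta$
polynomials of degree at most $D$ such that every degree $D$ lines table satisfies
\[
\Pr\big[G_\lambda(u)=f(u)\ \text{ and }\ f(u)\notin\{p(u):p\in\cP\}\big]\le\eta .
\]
\end{corollary}
\begin{proof}
Let $\cP$ consist of the polynomials of degree at most $D$ that agree with $f$ on
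at least an $\eta/4$ fraction of points. If there were $j=\lceil8/\eta\rceil$ of
them, inclusion--exclusion would give $1\ge j\eta/4-\binom j2D/q>1$.

Call $u$ explained if $f(u)=p(u)$ for some $p\in\cP$. Let $f'$ equal $u_1^{D+1}$
on explained points and $f$ elsewhere. If the displayed bound fails, then
Theorem~\ref{thm:ldt} gives a polynomial $p$ of degree at most $D$ with agreement
at least $\eta/2$ with $f'$. Explained points contribute at most
$(D+1)/q\le\eta/4$ to this agreement. Unexplained points contribute nothing if
$p\in\cP$, and less than $\eta/4$ otherwise. This is a contradiction.
\end{proof}

\section{Macaulay Bases}

We recall what we need from~\cite[Section 4]{ABSSW25}. Let $V\subseteq\F^t$ be
nonempty. A \emph{Macaulay basis} for $V$ is a finite set $\G$ of nonzero
polynomials vanishing on $V$, such that every polynomial $B$ vanishing on $V$ can
be written as
\[
B=\sum_{g\in\G}h_g\,g\qquad\text{with }\deg(h_gg)\le\deg B\text{ for all }g.
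\]
We write $\G(X)$ for the tuple $(g(X))_{g\in\G}$.

\begin{definition}
For $d\ge1$, we call $V\subseteq\F^t$ a \emph{$(t,\kappa,d)$-variety} if every
function on $V$ extends to a polynomial of degree at most $d$, and $V$ has a
Macaulay basis of $\kappa$ polynomials of degree at most $d+1$.
\end{definition}

\begin{fact}[{\cite[Section 4]{ABSSW25}}]\label{fact:var}
\leavevmode
\begin{enumerate}
\item For $H\subseteq\F$ with $|H|\ge2$, the cube $H^t$ is a
$(t,t,t(|H|-1))$-variety. Its basis consists of the polynomials
$\prod_{h\in H}(X_i-h)$.
\item Let $\{0,1\}^b_{\le1}$ be the set of Boolean vectors of weight at most one.
Then $(\{0,1\}^b_{\le1})^5$ is a $(5b,\,5b(b+1)/2,\,5)$-variety of size $(b+1)^5$.
Its basis consists of all $X_i^2-X_i$, and all $X_iX_j$ with $i<j$ in the same
block.
\end{enumerate}
\end{fact}

We also use polynomials with coefficients in an $\F$-vector space $W$. Extensions
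and Macaulay expansions exist for these too, by working one coordinate at a time.
Both are found by solving linear systems.

\section{Certifiers from Zero-on-Variety Tests}\label{sec:cert}

Let $W$ be a finite-dimensional $\F$-vector space. A \emph{table} is an arbitrary
function $\pi:W\to\F$. It is \emph{linear on} a tuple of vectors if some linear
map $W\to\F$ agrees with $\pi$ on every entry of the tuple.

\begin{definition}[Certifier]
A \emph{$(K,R)$-certifier} for $W$ has a set of at most $R$ coin sequences. To
each $\varphi\in W$ and each coin sequence it assigns a $K$-tuple $\Cert(\varphi)$
of vectors in $W$, whose first entry is $\varphi$. It is
\emph{$(\eps,\ell)$-sound} if every table $\pi$ has a list $\cL$ of at most $\ell$
linear maps $W\to\F$ such that, for every $\varphi\in W$,
\[
\pi(\varphi)\notin\{L(\varphi):L\in\cL\}\quad\Longrightarrow\quad
\Pr[\pi\text{ is linear on }\Cert(\varphi)]\le\eps .
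\]
\end{definition}

The list depends on $\pi$ but not on $\varphi$. No completeness condition is
needed, since a linear table is linear on every tuple. Reading $\varphi$ and a
basis gives a $(\dim W+1,1)$-certifier that is $(0,1)$-sound. We call this the
\emph{trivial} certifier. The goal of this section is the following.

\begin{framed}
\begin{theorem}\label{thm:cert}
For every $J\ge1$ there are $K=2^{O(J)}$ and $C_1,c_1>0$ with the following
property. Suppose that $n_0\ge2$, $T\ge C_1$, $\log n_0\le T^J$ and
$m\ge C_1((\log n_0)/T+\log T)$. Then every space of dimension at most $n_0$ has a
$(K,q^{C_1T})$-certifier that is $(q^{-c_1},q^{1/2})$-sound. Each of its tuples
can be computed in time $q^{C_1T}$.
\end{theorem}
\end{framed}

We first note that several vectors can be certified together. Define
$\Cert(\varphi_1,\dots,\varphi_j)$ by picking $a\in\F^j$ at random, and listing
$\varphi_1,\dots,\varphi_j$ followed by $\Cert(\sum_ia_i\varphi_i)$. This tuple
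has $K+j$ entries.

\begin{lemma}\label{lem:joint}
Let $\Cert$ be $(\eps,\ell)$-sound and let $\cL$ be the list of $\pi$. If no
$L\in\cL$ agrees with $\pi$ on all of $\varphi_1,\dots,\varphi_j$, then $\pi$ is
linear on $\Cert(\varphi_1,\dots,\varphi_j)$ with probability at most
$\eps+\ell/q$.
\end{lemma}
\begin{proof}
Put $\varphi=\sum_ia_i\varphi_i$. Except with probability $\ell/q$ over $a$, we
have $L(\varphi)\ne\sum_ia_i\pi(\varphi_i)$ for all $L\in\cL$. Fix such an $a$. If
$\pi(\varphi)\ne\sum_ia_i\pi(\varphi_i)$, then $\pi$ is never linear on the tuple.
Otherwise the soundness of $\Cert$ applies to $\varphi$.
\end{proof}

In the next two subsections, $e\ge2$ and $\Cert$ is an $(\eps,\ell)$-sound
$(K,R)$-certifier for $\F^{2e+1}$, where $0<\eps\le1/2$ and $\ell\ge1$. We assume
\begin{equation}\label{eq:q}
q\ \ge\ (e\ell/\eps)^{A_1},
\end{equation}
for a sufficiently large absolute constant $A_1$.

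\subsection{Opening a Polynomial at Two Points}

For $\tau\in\F$ let $\ev_\tau=(1,\tau,\dots,\tau^{2e})$. We identify a linear map
$L:\F^{2e+1}\to\F$ with the univariate polynomial $\tau\mapsto L(\ev_\tau)$, which
has degree at most $2e$.

Let $Q$ be an $s$-variate polynomial of degree at most $e$ with coefficients in
$W$. For a curve $\gamma:\F\to\F^s$ of degree at most $2$, the coefficients of
$Q\circ\gamma$ define a linear map
\[
\iota_\gamma:\F^{2e+1}\to W\qquad\text{with}\qquad
\iota_\gamma(\ev_\tau)=Q(\gamma(\tau)).
\]
We fix one affine parametrization of each line, so that lines are also curves.

\begin{framed}
\noindent\textbf{Algorithm 1: $\Open_Q(u_0,u_1)$, for $u_0,u_1\in\F^s$ (possibly
equal).}
\begin{enumerate}
\item Pick $b\in\F^s$ and set $\gamma(Z)=u_0+Z(u_1-u_0)+Z(Z-1)b$.
\item Pick $\tau\in\F\setminus\{0,1\}$ and set $u=\gamma(\tau)$.
\item Pick a nonzero direction. Let $\lambda$ be the line through $u$ in that
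direction, and let $\tau'$ satisfy $\lambda(\tau')=u$.
\item Output $\iota_\gamma(\Cert(\ev_0,\ev_1,\ev_\tau))$ followed by
$\iota_\lambda(\Cert(\ev_{\tau'}))$, using fresh coins for each.
\end{enumerate}
\end{framed}

The output has $2K+3$ entries, among them $Q(u_0)$ and $Q(u_1)$. There are at most
$q^{2s+4}R^2$ coin sequences.

\begin{lemma}\label{lem:open}
For every table $\pi$ and every such $Q$ there is a list $\cP_Q$ of at most
$8\ell/\eps$ polynomials over $\F$, of degree at most $2e$, with the following
property. If no $p\in\cP_Q$ satisfies both $p(u_0)=\pi(Q(u_0))$ and
$p(u_1)=\pi(Q(u_1))$, then $\pi$ is linear on $\Open_Q(u_0,u_1)$ with probability
at most $4\eps$.
\end{lemma}
\begin{proof}
Let $f=\pi\circ Q$. Let $\cP_Q$ be its list from Corollary~\ref{cor:list} with
$D=2e$ and $\eta=\eps/\ell$, which applies by~\eqref{eq:q}. For each curve
$\gamma$, let $\cL_\gamma$ be the list that $\Cert$ gives for the table
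$\pi\circ\iota_\gamma$. If $\pi$ is linear on the image of a tuple under
$\iota_\gamma$, then $\pi\circ\iota_\gamma$ is linear on that tuple. Consider four
events.
\begin{itemize}
\item[$\mathcal E_1$:] $\pi$ is linear on the output, but no $g\in\cL_\gamma$ has
$g(0)=f(u_0)$, $g(1)=f(u_1)$ and $g(\tau)=f(u)$.
\item[$\mathcal E_2$:] $\pi$ is linear on the output, but no $g\in\cL_\lambda$ has
$g(\tau')=f(u)$.
\item[$\mathcal E_3$:] Some $g\in\cL_\lambda$ has $g(\tau')=f(u)$, but no
$p\in\cP_Q$ has $p(u)=f(u)$.
\item[$\mathcal E_4$:] Some $g\in\cL_\gamma$ and $p\in\cP_Q$ have
$g\ne p\circ\gamma$ and $g(\tau)=p(u)$.
\end{itemize}
Lemma~\ref{lem:joint} gives $\Pr[\mathcal E_1]\le\eps+\ell/q$, and soundness gives
$\Pr[\mathcal E_2]\le\eps$. Since $\tau(\tau-1)\ne0$, the point $u$ is uniform, so
$(\lambda,u)$ is distributed as in the line-point test. The lists $\cL_\lambda$
are covered by at most $\ell$ lines tables, so
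$\Pr[\mathcal E_3]\le\ell\eta=\eps$. Finally, $\tau$ is independent of $\gamma$,
and $g-p\circ\gamma$ has degree at most $4e$. Hence
$\Pr[\mathcal E_4]\le\ell\cdot(8\ell/\eps)\cdot4e/(q-2)$. By~\eqref{eq:q}, these
bounds sum to at most $4\eps$.

Suppose that $\pi$ is linear on the output and none of the events occurs. Then
some $p\in\cP_Q$ has $p(u)=f(u)$, and some $g\in\cL_\gamma$ matches $f\circ\gamma$
at $0$, $1$ and $\tau$. As $\mathcal E_4$ fails, $g=p\circ\gamma$. So $p$ agrees
with $f$ at $u_0$ and $u_1$, contrary to the hypothesis.
\end{proof}

\subsection{One Step of the Recursion}

\begin{lemma}\label{lem:step}
Let $V$ be a $(t,\kappa,d)$-variety, let $e=2d^2$, and assume~\eqref{eq:q}. Then
every space $W$ with $\dim W\le|V|$ has a
$(4K+7,\ q^{13(t+\kappa)}R^4)$-certifier that is $(5\eps,\,8\ell/\eps)$-sound.
Computing a tuple takes four calls to $\Cert$ and time $q^{O(t+\kappa)}$.
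\end{lemma}
\begin{proof}
Write $V=\{v_1,\dots,v_M\}$. Let $w_1,\dots,w_M$ be a basis of $W$ padded with
zeros. Given $\varphi\in W$, write $\varphi=\sum_ja_jw_j$, with $a_j=0$ at the
padded positions. Choose polynomials of degree at most $d$ with these values on
$V$:
\[
P(v_j)=w_j,\qquad a(v_j)=a_j,\qquad S(v_j)=\sum_{l<j}a_lw_l,\qquad
\nx(v_j)=v_{j+1},\qquad \Delta(v_j)=[\,j=M\,].
\]
Here $v_{M+1}=v_1$, and $[\cdot]$ denotes an indicator. The polynomials $P$ and
$S$ take values in $W$, and $\nx$ takes values in $\F^t$. Only $a$ and $S$ depend
on $\varphi$.

\paragraph{The certificate.}
The polynomial
\[
B(X)=S(\nx(X))-S(X)-a(X)P(X)+\Delta(X)\varphi
\]
has degree at most $e$ and vanishes on $V$. Expand it as $B=\sum_gh_gg$ in the
Macaulay basis $\G$. Following~\cite{ABSSW25}, introduce a variable $Y_g$ for each
$g\in\G$, and set
\[
Q(X,Y)=S(X)+\sum_{g\in\G}Y_g\,h_g(X).
\]
Every $g$ is nonconstant, so $\deg Q\le e$. We have $Q(X,0)=S(X)$ and
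$Q(X,\G(X))=S(X)+B(X)$. Therefore
\begin{equation}\label{eq:id}
Q(X,\G(X))-Q(\nx(X),0)+a(X)P(X)-\Delta(X)\varphi=0 .
\end{equation}

\begin{framed}
\noindent\textbf{Algorithm 2: the new certifier, on input $\varphi$.}
\begin{enumerate}
\item Pick $x\in\F^t$.
\item Output $\varphi$, then $\Open_P(x,x)$, then
$\Open_Q\big((x,\G(x)),(\nx(x),0)\big)$, using fresh coins for each.
\end{enumerate}
\end{framed}

\paragraph{Efficiency.}
The tuple has $1+2(2K+3)=4K+7$ entries. The number of coin sequences is at most
$q^{5t+2\kappa+8}R^4\le q^{13(t+\kappa)}R^4$. Since $e<q$ and $\dim W\le q^t$, all
the linear algebra takes time $q^{O(t+\kappa)}$.

\paragraph{Soundness.}
Fix a table $\pi$. Each $p\in\cP_P$ defines a linear map
$L_p(\varphi)=\sum_ja_j\,p(v_j)$ on $W$. These maps form our list. It does not
depend on $\varphi$, because $P$ does not.

Suppose that $\pi(\varphi)\ne L_p(\varphi)$ for all $p\in\cP_P$. For $p\in\cP_P$
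and $p'\in\cP_Q$ put
\[
G_{p,p'}(X)=p'(X,\G(X))-p'(\nx(X),0)+a(X)p(X)-\Delta(X)\pi(\varphi).
\]
On $V$ we have $\G=0$, and $\nx$ permutes $V$. So the first two terms cancel when
summed over $V$, and
\[
\sum_{v\in V}G_{p,p'}(v)=L_p(\varphi)-\pi(\varphi)\ne0 .
\]
Thus $G_{p,p'}$ is a nonzero polynomial, of degree at most $2e(d+1)$. The
probability that one of these polynomials vanishes at $x$ is at most
$(8\ell/\eps)^2\cdot2e(d+1)/q$, which is at most $\eps$ by~\eqref{eq:q}.

Fix an $x$ at which none of them vanishes. If $\pi$ is linear on the output for
some coins, then~\eqref{eq:id} gives
\[
\pi(Q(x,\G(x)))-\pi(Q(\nx(x),0))+a(x)\,\pi(P(x))-\Delta(x)\,\pi(\varphi)=0 .
\]
If both openings were explained, by $p\in\cP_P$ and $p'\in\cP_Q$, this would say
that $G_{p,p'}(x)=0$. So one of the two openings satisfies the hypothesis of
Lemma~\ref{lem:open}. For this $x$, the table is therefore linear on the output
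with probability at most $4\eps$. The total is at most $5\eps$.
\end{proof}

\subsection{Choosing the Varieties}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
We take $C_1$ large in terms of $J$. For $0\le i<J$ define
\[
h_i=\lceil n_i^{1/T}\rceil,\qquad d_i=T(h_i-1),\qquad n_{i+1}=4d_i^2+1 .
\]
Then $n_{i+1}\le5T^2n_i^{2/T}$, and so
\[
\log n_i\le\frac{\log(5T^2)}{1-2/T}+\Big(\frac2T\Big)^i\log n_0
\le 2\log T+O(1)+\Big(\frac2T\Big)^i\log n_0 .
\]
This has two consequences. First, $d_i=O(Tn_0^{1/T})\le q^{O(1/C_1)}$, and in
particular $h_i\le q$. Second, $\log n_J\le2\log T+O(1)+2^J$, so
$n_J\le T^{5/2}$.

For $i<J$ let $V_i=H_i^T$, where $H_i\subseteq\F$ has size $h_i$. Let
$V_J=(\{0,1\}^b_{\le1})^5$ with $b=\lceil\sqrt T\rceil$, and put $d_J=5$ and
$n_{J+1}=4d_J^2+1=101$. By Fact~\ref{fact:var}, each $V_i$ is a
$(t,\kappa,d_i)$-variety with $t+\kappa=O(T)$ and $|V_i|\ge n_i$. So
Lemma~\ref{lem:step} with $V_i$ turns a certifier for $\F^{n_{i+1}}$ into one for
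any space of dimension at most $n_i$.

Put $\eps_0=q^{-1/(4A_1(J+1))}$. Start from the trivial certifier for $\F^{101}$,
which is $(\eps_0,1)$-sound. Apply Lemma~\ref{lem:step} with
$V_J,V_{J-1},\dots,V_0$ in turn. After $j$ steps the error is
$5^j\eps_0\le1/2$, and the list size is at most $(8/\eps_0)^j$. Before each step,
\[
(e\ell/\eps)^{A_1}\le e^{A_1}(8/\eps_0)^{A_1(J+1)}
=e^{A_1}\cdot8^{A_1(J+1)}\cdot q^{1/4}\le q ,
\]
so~\eqref{eq:q} holds. At the end the list size is at most $q^{1/2}$, and the
error is at most $\sqrt{\eps_0}$. The tuple length is $2^{O(J)}$. The number of
coin sequences and the running time are $q^{2^{O(J)}T}$.
\end{proof}

\section{A Rank Gap in Polynomial Time}\label{sec:rank}

This section adapts the method of~\cite{OAIa} to matrix rank.

\begin{lemma}\label{lem:rank}
Given a $3$-CNF formula $\Phi$ of size $n$ and an integer $r\ge1$, one can compute
in time $\poly(n,r)$ an index set $\Lambda\ni0$ and a system of homogeneous linear
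equations, with coefficients in $\F_2$, in the entries of a
$\Lambda\times\Lambda$ matrix, such that:
\begin{enumerate}
\item If $\Phi$ is satisfiable, then $zz^\top$ is a solution for some
$z\in\F_2^\Lambda$ with $z_0=1$.
\item Otherwise, every solution $M\in\F^{\Lambda\times\Lambda}$ with
$M_{00}\ne0$ has rank greater than $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the variables are indexed by $[n]$, and that there is at least
one clause and no empty clause. Let $f_1,\dots,f_n\in\F_2[X]$ be the first $n$
irreducible polynomials. Put $D=\sum_i\deg f_i$ and $B=r^2D+17r$. For
$a\in\{0,1\}^n$, let $A_a\in\F_2[X]$ have degree less than $D$ and satisfy
$A_a\equiv a_i\pmod{f_i}$ for all $i$.

Let $\sigma=(\Gamma,b)$ range over pairs of a clause $\Gamma$ and a satisfying
assignment $b$ to its variables. The set $\Lambda$ consists of $0$ and all triples
$(\sigma,j,l)$ with $0\le j\le B$ and $0\le l\le jD$. Let
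$Z_{\sigma,j}\in\F_2[X]^\Lambda$ have entry $X^l$ at each position $(\sigma,j,l)$,
and zeros elsewhere. Let $e_0$ be the unit vector at $0$, and put
\[
\mu_{\sigma,j}=e_0^\top MZ_{\sigma,j}.
\]
This is a polynomial in $X$ of degree at most $jD$. We impose three conditions.
\begin{itemize}
\item[(R1)] $Z_{\sigma,j}^\top MZ_{\sigma,j'}=\mu_{\sigma,j+j'}$ whenever
$j+j'\le B$.
\item[(R2)] For each $j\le B$, the sum $\sum_b\mu_{(\Gamma,b),j}$ is the same for
all $\Gamma$. For $j=0$ it equals $M_{00}$.
\item[(R3)] For $\sigma=(\Gamma,b)$, each variable $i$ of $\Gamma$ and each
$j\le B$, the polynomial $f_i^j$ divides
$\sum_{l=0}^j\binom jl(-b_i)^{j-l}\mu_{\sigma,l}$.
\end{itemize}
Comparing coefficients, after taking remainders in (R3), gives $\poly(n,r)$
homogeneous linear equations over $\F_2$.

\paragraph{Completeness.}
Let $a$ satisfy $\Phi$. Put $z_0=1$, and let $z_{(\sigma,j,l)}$ be the coefficient
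of $X^l$ in $[a|_\Gamma=b]\cdot A_a^j$. For $M=zz^\top$ we get
$\mu_{\sigma,j}=\langle z,Z_{\sigma,j}\rangle=[a|_\Gamma=b]\cdot A_a^j$. The sum
in (R3) is $[a|_\Gamma=b]\cdot(A_a-b_i)^j$. All three conditions follow.

\paragraph{Soundness.}
Let $M$ be a solution of rank at most $r$ with $M_{00}\ne0$. We construct a
satisfying assignment. Put $\KK=\F(X)$.

By (R1), the matrix $(\mu_{\sigma,j+j'})$ with $0\le j\le B-r$ and $0\le j'\le r$
has rank at most $r$ over $\KK$. Its columns are therefore dependent, so
$\mu_{\sigma,0},\dots,\mu_{\sigma,B-r}$ satisfy a linear recurrence of order at
most $r$. Continuing this recurrence gives a $\KK$-linear map
$\lambda_\sigma:\KK[Y]\to\KK$ with
\[
\lambda_\sigma(Y^j)=\mu_{\sigma,j}\qquad\text{for }j\le B-r,
\]
whose kernel contains an ideal generated by a monic polynomial of degree at most
$r$. Let $G_\sigma$ be the monic generator of the largest ideal in this kernel.

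The map $\lambda_\Gamma=\sum_b\lambda_{(\Gamma,b)}$ vanishes on the multiples of
$\prod_bG_{(\Gamma,b)}$, which has degree at most $8r$. So for two clauses,
$\lambda_\Gamma-\lambda_{\Gamma'}$ vanishes on the multiples of a monic polynomial
of degree at most $16r$. By (R2) it also vanishes on $Y^j$ for $j<16r$. Hence all
the $\lambda_\Gamma$ equal a single map $\lambda$.

Since $\lambda(1)=M_{00}\ne0$, the largest ideal in $\ker\lambda$ is proper. Its
generator thus has a root $\theta$ in the algebraic closure $\overline\KK$. This
generator divides $\prod_bG_{(\Gamma,b)}$ for every $\Gamma$. So each clause
$\Gamma$ has a satisfying assignment $b^\Gamma$ with
$G_{(\Gamma,b^\Gamma)}(\theta)=0$.

For each $i$, choose an irreducible factor of $f_i$ in $\F[X]$, and extend its
valuation to a valuation $\val_i$ on $\overline\KK$. Then $\val_i(f_i)\ge1$, and
$0\le\val_i(h)\le\deg h$ for every nonzero $h\in\F[X]$.

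\begin{claim}\label{clm:val}
If $\sigma=(\Gamma,b)$ and $G_\sigma(\theta)=0$, then $\val_i(\theta-b_i)>0$ for
every variable $i$ of $\Gamma$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:val}]
Let $\rho=\deg G_\sigma$, so that $1\le\rho\le r$. Put
$\nu_j=\lambda_\sigma((Y-b_i)^j)$. For $j\le B-r$, this is a polynomial of degree
at most $jD$, and $\val_i(\nu_j)\ge j$ by (R3).

The elements $(Y-b_i)^l$ with $0\le l<\rho$ form a basis of $\KK[Y]/(G_\sigma)$.
Let $U$ be the matrix of multiplication by $Y-b_i$ in this basis, and let
$H_j=(\nu_{j+l+l'})_{0\le l,l'<\rho}$. Then $H_j=H_0U^j$. The matrix $H_0$
represents the bilinear form $\lambda_\sigma(gh)$, which is nondegenerate by the
maximality of $(G_\sigma)$. Its entries are polynomials, and its determinant has
degree at most $r^2D$. So every entry of $H_0^{-1}$ has valuation at least
$-r^2D$.

Take $j=r^2D+1$. Since $j+2\rho-2\le B-r$, every entry of $H_j$ has valuation at
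least $j$. Hence every entry of $U^j=H_0^{-1}H_j$ has positive valuation. So does
every eigenvalue, as one sees from a coordinate of least valuation in an
eigenvector. One of these eigenvalues is $(\theta-b_i)^j$.
\end{proof}

The valuations $\val_i(\theta)$ and $\val_i(\theta-1)$ cannot both be positive. So
the assignments $b^\Gamma$ agree on their shared variables, and together they
satisfy $\Phi$.
\end{proof}

\section{Proof of the Main Theorem (Theorem~\ref{thm:main})}\label{sec:main}

We take $C$ large in terms of $J$. Note that $n\le q^T$.

\paragraph{The verifier.}
Apply Lemma~\ref{lem:rank} with $r=m$. Let $\cM\subseteq\F^{\Lambda\times\Lambda}$
be the solution space, and let $W$ be its dual. The linear maps $W\to\F$ are
exactly the evaluations at matrices $M\in\cM$. As $m\le n$, we have
$\dim W\le|\Lambda|^2\le n^{O(1)}$. So Theorem~\ref{thm:cert} supplies a certifier
$\Cert$ for $W$.

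Take $\mathcal X$ and $\mathcal Y$ from Fact~\ref{fact:bias} with
$\nu=|\Lambda|$. For $y\in\mathcal Y$, $x\in\mathcal X$ and $b\in\{0,1\}$, define
elements of $W$ by
\[
\one(M)=M_{00},\qquad \varphi^b_{y,x}(M)=(y+be_0)^\top Mx .
\]
Let $\omega\in\Omega$ consist of $y$, $x$, and the coins of
$\Cert(\one,\varphi^0_{y,x},\varphi^1_{y,x})$. Write this tuple as
$(w_1(\omega),\dots,w_K(\omega))$, so that $K$ now denotes its length. Then
$K=2^{O(J)}$ and $|\Omega|=q^{O(T)}$. We say that $\omega$ \emph{accepts} a table
$\pi$ if
\[
\pi\text{ is linear on the tuple},\qquad\pi(\one)\ne0,\qquad\text{and}\qquad
\pi(\varphi^0_{y,x})=0\ \text{ or }\ \pi(\varphi^1_{y,x})=0 .
\]

\begin{claim}\label{clm:pcp}
If $\Phi$ is unsatisfiable, then every table is accepted with probability at most
$\eps^*=q^{-c_1}+9q^{-1/2}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:pcp}]
Let $M\in\cM$ have $M_{00}\ne0$, so that its rank exceeds $m$. Vectors in
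$\F_2^\Lambda$ that are independent over $\F_2$ are also independent over $\F$. So
$\{y\in\F_2^\Lambda:y^\top M=0\}$ has codimension greater than $m$. By both items
of Fact~\ref{fact:bias}, $\Pr[\varphi^b_{y,x}(M)=0]\le4/q$ for each $b$.

Now fix a table $\pi$ and its list of at most $q^{1/2}$ matrices. Suppose that
$\omega$ accepts. If some $M$ on the list agrees with $\pi$ on $\one$,
$\varphi^0_{y,x}$ and $\varphi^1_{y,x}$, then $M_{00}\ne0$ and
$\varphi^b_{y,x}(M)=0$ for some $b$. This happens with probability at most
$q^{1/2}\cdot8/q$. By Lemma~\ref{lem:joint}, acceptance without such an $M$ has
probability at most $q^{-c_1}+q^{-1/2}$.
\end{proof}

\paragraph{The hypergraph.}
The vertices are the pairs $(\omega,a)\in\Omega\times\F^K$. The \emph{vector} of
$(\omega,a)$ is $\sum_ia_iw_i(\omega)\in W$. Fix $\zeta\in\F$ with $\Tr(\zeta)=1$.
A \emph{$(y,x,b)$-witness} is a sequence of $2(K+1)$ vertices, with repetitions
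allowed, whose vectors have their sum in
\[
\zeta\one+\F\cdot\varphi^b_{y,x}.
\]
Put $k=4(K+1)$. A set of $k$ vertices is an edge if, for some $y$ and $x$, it
contains both a $(y,x,0)$-witness and a $(y,x,1)$-witness.

\paragraph{Efficiency.}
There are $N=|\Omega|q^K=q^{O(T)}$ vertices. Since $k$ is constant, the edges can
be listed by exhaustive search in time $q^{O(T)}$. The implied constants depend
only on $J$.

\paragraph{Completeness.}
Let $M=zz^\top$ be as in Lemma~\ref{lem:rank}. Give a vertex with vector $w$ the
color $\Tr(w(M))\in\F_2$. Consider an edge, with its pair $(y,x)$, and put
$b=\langle y,z\rangle\in\F_2$. Then
$\varphi^b_{y,x}(M)=(\langle y,z\rangle+b)\langle z,x\rangle=0$. So the colors
along the $(y,x,b)$-witness sum to $\Tr(\zeta M_{00})=1$. The witness has even
length, so both colors occur in it.

\paragraph{Soundness.}
Suppose that $\Phi$ is unsatisfiable, and let $I$ be an independent set of size
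$\delta N$. If $|I|<k$, then $\delta<k/q^K\le1/q$ and we are done. Otherwise, for
each $(y,x)$ there is a bit $b=b(y,x)$ such that $I$ contains no
$(y,x,b)$-witness. Indeed, two witnesses inside $I$ could be padded to an edge
inside $I$.

Let $U_\omega$ be the span of the $w_i(\omega)$. Let $I_\omega\subseteq U_\omega$
be the set of vectors of the vertices $(\omega,a)\in I$, and let
$\delta_\omega=|I_\omega|/|U_\omega|$. The map from $a$ to its vector is linear
and onto $U_\omega$, so $\E_\omega\delta_\omega\ge\delta$.

The characters of $U_\omega$ are $u\mapsto(-1)^{\Tr\alpha(u)}$, where $\alpha$
ranges over the $\F$-linear maps $U_\omega\to\F$. Let $\widehat I_\omega(\alpha)$
be the Fourier coefficients of the indicator of $I_\omega$. They are real, and
\[
\widehat I_\omega(0)=\delta_\omega,\qquad
\sum_\alpha\widehat I_\omega(\alpha)^2=\delta_\omega,\qquad
\Pr_{u\in U_\omega}[u,\,u+h\in I_\omega]
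=\sum_\alpha\widehat I_\omega(\alpha)^2(-1)^{\Tr\alpha(h)}
\]
for every $h\in U_\omega$. Let $\cD_\omega$ be the distribution that gives
$\alpha$ probability $\widehat I_\omega(\alpha)^2/\delta_\omega$. If
$\delta_\omega=0$, let it be concentrated on $0$.

\begin{claim}\label{clm:fourier}
Fix $\omega_0\in\Omega$, with its pair $(y,x)$. Write $w_i=w_i(\omega_0)$ and
$\varphi=\varphi^{b(y,x)}_{y,x}$. Let $\omega_1,\dots,\omega_K$ satisfy
$w_i(\omega_i)=w_i$. Draw $\alpha_i\sim\cD_{\omega_i}$ independently for
$0\le i\le K$. Then
\[
\Pr\big[\alpha_0(\one)\ne0,\ \ \alpha_0(\varphi)=0,\ \
\alpha_i(w_i)=\alpha_0(w_i)\text{ for }1\le i\le K\big]
\ \ge\ \prod_{i=0}^K\delta_{\omega_i}.
\]
\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:fourier}]
We may assume that every $\delta_{\omega_i}$ is positive. Pick
$u_i\in U_{\omega_i}$ and $t_i\in\F$ independently for $0\le i\le K$. Set
\[
u_0'=u_0+\zeta\one+t_0\varphi+\sum_{i=1}^Kt_iw_i,\qquad
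u_i'=u_i+t_iw_i\quad(1\le i\le K).
\]
Then $u_i'\in U_{\omega_i}$. In characteristic $2$, these $2(K+1)$ vectors sum to
$\zeta\one+t_0\varphi$. Since $I$ contains no $(y,x,b(y,x))$-witness, it never
happens that $u_i,u_i'\in I_{\omega_i}$ for all $i$. We expand the probability of
this event in characters and average over the $t_i$. This gives
\[
0=\sum_{\alpha_0,\dots,\alpha_K}(-1)^{\Tr(\zeta\alpha_0(\one))}
\prod_{i=0}^K\widehat I_{\omega_i}(\alpha_i)^2 ,
\]
where the sum is over the tuples with $\alpha_0(\varphi)=0$ and
$\alpha_i(w_i)=\alpha_0(w_i)$ for all $i\ge1$. The zero tuple contributes
$\prod_i\delta_{\omega_i}^2$, and every term with $\alpha_0(\one)=0$ is
nonnegative. So the terms with $\alpha_0(\one)\ne0$ have total absolute value at
least $\prod_i\delta_{\omega_i}^2$. Dividing by $\prod_i\delta_{\omega_i}$ proves
the claim.
\end{proof}

We now define a random table $\pi$, independently at each $w\in W$. Pick
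$i\in[K]$, then pick $\omega'$ among the elements of $\Omega$ with
$w_i(\omega')=w$. Draw $\alpha\sim\cD_{\omega'}$ and set $\pi(w)=\alpha(w)$. If
there is no such $\omega'$, set $\pi(w)=0$.

Fix $\omega_0$, and keep the notation of Claim~\ref{clm:fourier}. For a linear map
$\alpha_0:U_{\omega_0}\to\F$, let $p_i(\alpha_0)$ be the probability that
$\alpha_i(w_i)=\alpha_0(w_i)$, when $\omega_i$ is uniform subject to
$w_i(\omega_i)=w_i$ and $\alpha_i\sim\cD_{\omega_i}$. Then
$\Pr[\pi(w_i)=\alpha_0(w_i)]\ge p_i(\alpha_0)/K$.

The values of $\pi$ at distinct vectors are independent. If a vector is repeated
in the tuple, we use one of its indices and note that the remaining factors
$p_i(\alpha_0)/K$ are at most $1$. So $\pi$ agrees with $\alpha_0$ on the whole
tuple with probability at least $K^{-K}\prod_ip_i(\alpha_0)$. If it does, and if
$\alpha_0(\one)\ne0$ and $\alpha_0(\varphi)=0$, then $\omega_0$ accepts $\pi$.
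Averaging over $\alpha_0\sim\cD_{\omega_0}$ and using Claim~\ref{clm:fourier}, we
get
\[
\Pr_\pi[\omega_0\text{ accepts }\pi]\ \ge\
K^{-K}\,\delta_{\omega_0}\prod_{i=1}^K
\E_{\omega}\big[\delta_{\omega}\ \big|\ w_i(\omega)=w_i(\omega_0)\big].
\]
Now average over $\omega_0$. By Fact~\ref{fact:jensen}, some table is accepted
with probability at least $K^{-K}\delta^{K+1}$. Claim~\ref{clm:pcp} then gives
\[
\delta\le(K^K\eps^*)^{1/(K+1)}\le q^{-c}=2^{-cm}
\]
for a constant $c\in(0,1)$ depending only on $J$, once $C$ is large enough. This
completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
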